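# The sharp range and the weak-type endpoint for integral $k$-spherical maximal functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $k\ge3$ and $d\ge 2k(k-1)$. We prove that the integral $k$-spherical maximal function is bounded on $\ell^p(\mathbb Z^d)$ if and only if $p>d/(d-k)$, and that it is of weak type at $p=d/(d-k)$. Somewhat smaller dimensions suffice: for $k=3,4,5$ we need only $d\ge 11,16,24$. In all remaining dimensions covered by the theorem of Anderson, Cook, Hughes and Kumchev, we strictly enlarge their range of $p$.

## 1. Introduction

For integers $d>k$ and $\lambda\ge1$, and for $f:\mathbb Z^d\to\mathbb C$, put
$$A_\lambda f(x)=\lambda^{1-d/k}\sum_{|y_1|^k+\dots+|y_d|^k=\lambda}f(x-y),\qquad A_*f=\sup_{\lambda}|A_\lambda f|.$$
If $f$ is the unit mass at the origin, then $A_*f(x)\asymp|x|^{k-d}$ for $x\ne0$. So $A_*$ is unbounded on $\ell^p$ for $p\le d/(d-k)$.

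### Previous results

For $k=2$ and $d\ge5$, Magyar, Stein and Wainger [MSW] proved boundedness for $p>d/(d-2)$, and Ionescu [I] proved restricted weak type at the endpoint.

For $k\ge3$, Hughes [H1, Conjectures 1 and 2] conjectured boundedness for $p>d/(d-k)$ and restricted weak type at $p=d/(d-k)$. The conjectures concern all dimensions in which the $k$-spheres contain the expected number of lattice points.

The first results for $k\ge3$ are due to Magyar [M] and Hughes [H1, H2]. To my knowledge, the best is that of Anderson, Cook, Hughes and Kumchev [ACHK, Theorem 1]. They set
$$d_0=d_0(k)=k^2-\max_{2\le j\le k-1}\frac{kj-\min(2^j+2,\,j^2+j)}{k+1-j}$$
and prove boundedness when $d>d_0$ and $p'<\min(d/k,\,2+2\delta_0)$. Here $p'$ is the conjugate exponent and
$$k\delta_0=\begin{cases}(d-d_0)/(k^2+k-d_0),& d\le k^2+k,\\ 1+(d-k^2-k)\max\{2^{1-k},(k^2-k)^{-1}\},& d>k^2+k.\end{cases}$$
Since $d_0\le k^2$ and $\delta_0\le(d-d_0)/k^2$, their range is contained in
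$$p>\frac{d}{d-d_0/2}.\tag{1.1}$$
As $d_0>2k$, it falls short of the conjectured range for every $k\ge3$ and every $d$.

### New results

Let $r_j=\min\{2^j,j(j+1)\}$. Put $\sigma_3=9$, $\rho_3=12$, $\rho_4=16$, and
$$\sigma_k=\min_{2\le j\le k-1}\frac{r_j+(k-j)k(k+1)}{k+1-j}\quad(k\ge4),$$
$$\rho_k=2\min_{2\le j\le k-3}\frac{2r_j+(k-1-j)k(k-1)}{k+1-j}\quad(k\ge5).$$
Let $\kappa$ be the decreasing affine function with $\kappa(\sigma_k)=\sigma_k/2$ and $\kappa(\rho_k)=2$. Define $D_k$ by $\kappa(D_k)=k$, that is,
$$D_k=\rho_k-\frac{2(k-2)}{\sigma_k-4}(\rho_k-\sigma_k).$$
Then $\sigma_k<D_k<\rho_k\le2k(k-1)$.

**Theorem 1.** *Let $k\ge3$ and $d>D_k$. Then*
$$\#\{x:A_*f(x)>t\}\le C_{d,k}\,t^{-p}\|f\|_p^p\qquad\text{for } p=\frac d{d-k}\text{ and all }t>0.$$
*Moreover, $A_*$ is bounded on $\ell^p(\mathbb Z^d)$ if and only if $p>d/(d-k)$.*

**Theorem 2.** *Let $k\ge3$ and $\sigma_k<d\le D_k$. Then $A_*$ is bounded on $\ell^p(\mathbb Z^d)$ for $p>d/(d-\kappa(d))$.*

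| $k$ | 3 | 4 | 5 | 6 | 7 | 8 | 9 | 10 |
|---|---|---|---|---|---|---|---|---|
| $\sigma_k$ | 9 | 14 | 68/3 | 100/3 | 46 | 304/5 | 233/3 | 482/5 |
| $\rho_k$ | 12 | 16 | 24 | 38 | 284/5 | 80 | 320/3 | 964/7 |
| least $d$ in [ACHK] | 10 | 16 | 24 | 35 | 47 | 62 | 79 | 97 |
| least $d>\sigma_k$ | 10 | 15 | 23 | 34 | 47 | 61 | 78 | 97 |
| least $d$ in Theorem 1 | 11 | 16 | 24 | 37 | 55 | 76 | 102 | 131 |

Theorem 1 proves both of Hughes's conjectures for $d>D_k$, with weak type in place of restricted weak type. For $k=4,5$ it applies in every dimension covered by [ACHK]. For example, when $(k,d)=(4,16)$ the range $p>21/11$ becomes the optimal $p>4/3$.

In Theorem 2 we have $\kappa(d)<\sigma_k/2\le d_0/2$. By (1.1), the two theorems together strictly improve [ACHK] for every pair $(k,d)$ treated there. They also lower the least admissible dimension for $k=4,5,6,8,9$. We do not settle the conjectures for $d\le D_k$.

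### Method

Earlier work treats the minor arcs by interpolating an $\ell^2$ bound with the trivial $\ell^1$ bound. We instead estimate directly the $\ell^p(\mathbb Z)$ operator norm of convolution with $N^{-1}e(\theta y^k)\mathbf 1_{[0,N)}(y)$.

A localized $T^*T$ argument, modelled on the Fefferman–Stein argument for Bochner–Riesz means [F], bounds this norm by $N^{-1/p'}$ plus an off-diagonal term. The first term contributes $N^{k-d/p'}$, exactly as the point mass does. The second is controlled, on average in $\theta$, by Weyl sums of degree $k-1$.

The same inequality shows that the major arcs satisfy a strong bound at the endpoint. Weak type then follows by truncating $f$ at a height depending on the scale, as in [UZ].

### Notation and quoted results

We write $e(x)=e^{2\pi ix}$, $\mathbb T=\mathbb R/\mathbb Z$, and $\|x\|$ for the distance from $x$ to $\mathbb Z$. Implicit constants may depend on $k$, $d$, the Lebesgue exponents and $\varepsilon$. The notation $X\lessapprox Y$ means $X\lesssim N^\varepsilon Y$ for every $\varepsilon>0$. Integrals without a stated domain or measure are over $\mathbb T$.

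Write $\sigma=\sigma_k$ and $\rho=\rho_k$. We shall use
$$\max\{4k-4,\tfrac23k(k+1)\}\le\sigma<\rho,\qquad \sigma\ge4k-2\ \text{ if }k\ge4,\tag{1.2}$$
$$\rho\ge\tfrac65k(k-1),\qquad \rho\ge2r_{\lfloor k/2\rfloor}+2r_{\lceil k/2\rceil}.\tag{1.3}$$
For $k\le10$ these can be read from the table.

For larger $k$, note that the fractions defining $\sigma$ and $\rho$ equal, respectively,
$$k^2-\frac{kj-r_j}{k+1-j}\qquad\text{and}\qquad k(k-1)-\frac{2(k(k-1)-r_j)}{k+1-j}.$$
Since $r_j\ge j^2-j$, we get $k^2-k\le\sigma\le d_0\le k^2$ and $\rho\ge2(k-2)(k-3)$. For $k\ge11$ the last quantity is at least $(k+1)^2$ and at least $\frac65k(k-1)$, and (1.2) and (1.3) follow.

Besides interpolation, the Hardy–Littlewood maximal theorem and the divisor bound, we use four known results.

**(A)** Let $\gamma:[0,1]\to\mathbb R^j$ satisfy $\|\gamma\|_{C^{j+1}}\le C$ and $|\det(\gamma',\dots,\gamma^{(j)})|\ge1/C$. Let $s=j(j+1)/2$ and $Y\ge1$. Then
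$$\sum_{i=1}^s\gamma(x_i/Y)=\sum_{i=1}^s\gamma(y_i/Y)$$
has $O_{C,j,\varepsilon}(Y^{s+\varepsilon})$ solutions in integers $0\le x_i,y_i\le Y$.

This is the standard discrete consequence of the Bourgain–Demeter–Guth decoupling theorem [BDG], in the uniform form [GLYZ, Lemma 3.6]. For the moment curve it is Vinogradov's mean value theorem [BDG, W2].

**(B)** (Weyl; [V, Lemma 2.4].) Let $P$ be a real polynomial of degree $k$ with leading coefficient $\theta$. If $(a,q)=1$ and $|\theta-a/q|\le q^{-2}$, then
$$N^{-1}\Big|\sum_{0\le y<N}e(P(y))\Big|\lessapprox(q^{-1}+N^{-1}+qN^{-k})^{2^{1-k}}.$$

**(C)** (Hua; [V, Theorem 7.1].) For integers $a_1,\dots,a_n$,
$$q^{-1}\Big|\sum_{y\bmod q}e\Big(\frac{a_1y+\dots+a_ny^n}q\Big)\Big|\lesssim q^\varepsilon\Big(\frac{\gcd(q,a_1,\dots,a_n)}q\Big)^{1/n}.$$

**(D)** ([V, Theorem 7.3].) Uniformly in $\xi$, $\ \big|\int_0^1e(\beta x^k+\xi x)\,dx\big|\lesssim(1+|\beta|)^{-1/k}$.

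## 2. An $\ell^p$ van der Corput inequality

Let $N\ge1$ be an integer. Let $u:\mathbb Z\to\mathbb C$ have modulus $1$ on $[0,N)$ and vanish elsewhere. Define
$$Tf=N^{-1}u*f,\qquad K_h=N^{-1}\sum_yu(y+h)\overline{u(y)},\qquad Sf(x)=N^{-1}\sum_{h\ne0}K_hf(x-h).$$
Thus $T^*T=N^{-1}\mathrm{Id}+S$. For $2\le m\le\infty$ put
$$\nu_m=\|T\|_{\ell^{m'}\to\ell^{m'}},\qquad \omega_m=\big(N^{1-2/m}\|S\|_{\ell^{m'}\to\ell^m}\big)^{1/2}.$$

**Lemma 3.** *For $2\le m<\infty$,*
$$\nu_m\lesssim N^{-1/m}+\omega_m,\qquad \omega_m^m\le N^{-1}\sum_{h\ne0}|K_h|^{m/2}.$$
*Also $\omega_2\le\nu_2\le1$ and $\omega_\infty\le1$, and $\omega_m$ is a log-convex function of $1/m$.*

*Proof.* Let $p=m'$. If $f$ is supported in an interval of length $N$, then $Tf$ is supported in one of length $2N$. By Hölder's inequality and $\|f\|_2\le\|f\|_p$,
$$\|Tf\|_p^2\le(2N)^{1-2/m}\big(N^{-1}\|f\|_2^2+\langle Sf,f\rangle\big)\le2\big(N^{-2/m}+\omega_m^2\big)\|f\|_p^2.$$
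Split a general $f$ into its restrictions to consecutive intervals of length $N$. Their images under $T$ have boundedly overlapping supports, so the first inequality follows.

The second is Young's inequality $\ell^{m/2}*\ell^{m'}\subset\ell^m$.

The multiplier of $S$ takes values in $[-N^{-1},\nu_2^2]$, and testing on a point mass gives $\nu_2^2\ge N^{-1}$. Hence $\omega_2\le\nu_2$. The bounds $\nu_2,\omega_\infty\le1$ are trivial, and log-convexity is the Riesz–Thorin theorem. ∎

## 3. Three counting lemmas

From now on $N\ge2$. We first need Hua's lemma and Bourgain's variant of it [B], uniformly in the polynomial. The supremum over $\xi$ is handled as in [ACHK, Lemma 3.2].

**Lemma 4.** *Let $P\in\mathbb Z[y]$ have degree $n\le k$ and coefficients $O(N^k)$. Let $\mathcal I\subset[0,N)$ be an interval, and put $F(\alpha,\xi)=N^{-1}\sum_{y\in \mathcal I}e(\alpha P(y)+\xi y)$. Then*

(a) $\int|F(\alpha,0)|^{2^j}d\alpha\lessapprox N^{-j}$ *for $1\le j\le n$;*

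(b) $\int\sup_\xi|F(\alpha,\xi)|^{j(j+1)}d\alpha\lessapprox N^{-j}$ *for $2\le j\le n$.*

*Proof.* (a) The case $j=1$ holds because $P$ takes each value at most $n$ times.

Suppose the claim holds for some $j<n$. Weyl differencing gives
$$|F(\alpha,0)|^{2^j}\lesssim N^{-j-1}\sum_vc_ve(\alpha v),$$
where $c_v$ counts certain tuples with $|h_1|,\dots,|h_j|<N$, $y\in\mathcal I$ and $\Delta_{h_1}\cdots\Delta_{h_j}P(y)=v$. If all $h_i\ne0$, this difference is divisible by each $h_i$ and is nonconstant in $y$. Hence $c_0\lesssim N^j$, and $c_v\lessapprox1$ for $v\ne0$.

Also $|F(\alpha,0)|^{2^j}=\sum_vb_ve(-\alpha v)$ with $b_v\ge0$, $\sum b_v\le1$ and $b_0\lessapprox N^{-j}$. Multiplying and integrating gives the claim for $j+1$.

(b) Let $Z$ be the set of real parts of the complex zeros of $P^{(j)}$. A dyadic decomposition according to the distance from $Z$ splits $\mathcal I\cap\mathbb Z$ into $O(\log N)$ blocks $\{y_0,\dots,y_0+Y\}$. For each block, either $Y=0$ or $[y_0,y_0+Y]$ has distance at least $Y$ from $Z$. It suffices to treat one block with $Y\ge1$.

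Define $\varphi$ by $\varphi(0)=\dots=\varphi^{(j-1)}(0)=0$ and
$$\varphi^{(j)}(x)=\frac{P^{(j)}(y_0+Yx)}{P^{(j)}(y_0)}=\prod_{\zeta}\Big(1+\frac{xY}{y_0-\zeta}\Big),$$
where $\zeta$ runs over the zeros of $P^{(j)}$ with multiplicity. Each factor has bounded coefficients and has modulus in $[1/2,2]$ on $[0,1]$. So $\gamma(x)=(x,\dots,x^{j-1},\varphi(x))$ satisfies the hypotheses of (A) uniformly. Moreover, $\gamma((y-y_0)/Y)$ is an affine function of $(y,\dots,y^{j-1},P(y))$.

Let $s=j(j+1)/2$. By (A), the system
$$\sum_{i\le s}(x_i^l-y_i^l)=0\quad(1\le l<j),\qquad\sum_{i\le s}(P(x_i)-P(y_i))=0$$
has $\lessapprox N^s$ solutions in the block.

Expand the $s$-th power of the sum over the block, and group the terms by $\mathbf v=(\sum y_i,\dots,\sum y_i^{j-1})$. The result has the form $\sum_{\mathbf v}a_{\mathbf v}(\alpha)e(\xi v_1)$, with $O(N^{j(j-1)/2})$ terms. By Cauchy–Schwarz its squared modulus is $\lesssim N^{j(j-1)/2}\sum_{\mathbf v}|a_{\mathbf v}(\alpha)|^2$, uniformly in $\xi$.

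The integral of $\sum|a_{\mathbf v}|^2$ counts solutions of the system above. Since $j(j-1)/2+s-2s=-j$, part (b) follows. ∎

The next lemma is Vinogradov's device for passing from mean values to individual sums. Its use for mean values over minor arcs follows an idea of Wooley [W1].

Fix $n\ge3$ and $0<\delta\le1/4$, and put $t=n(n+1)$. For $\mathbf a\in\mathbb T^n$ let
$$G(\mathbf a)=\max_{\mathcal I\subset[1,2N]}N^{-1}\Big|\sum_{y\in\mathcal I}e(a_1y+\dots+a_ny^n)\Big|,$$
where the maximum is over intervals. Call $\mathbf a$ and $\mathbf b$ *close* if $\|a_l-b_l\|\le\delta N^{-l}$ for all $l$.

**Lemma 5.** *There is a function $\Gamma\ge0$ on $\mathbb T$ with $\int\Gamma\lessapprox N^{-n}$ and the following property. Let $(\mathbf a_i)$ be a finite family in $\mathbb T^n$ with common last coordinate $\alpha$. Let $M_i$ be the number of indices $i'$ such that $\mathbf a_{i'}$ is close to $\mathbf a_i$. Then*
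$$\sum_i\frac{G(\mathbf a_i)^t}{M_i}\lesssim_\delta\Gamma(\alpha).$$

*Proof.* Completing the sum in the variable $a_1$ costs a power of $\log N$, so (A) gives $\int_{\mathbb T^n}G^t\lessapprox N^{-t/2}$. Put
$$\Gamma(\alpha)=N^{n(n-1)/2}\int_{\mathbb T^{n-1}}G(\mathbf b,\alpha)^t\,d\mathbf b.$$
Then $\int\Gamma\lessapprox N^{-n}$.

Let $B_i\subset\mathbb T^{n-1}$ be the box with sides $\delta N^{-l}$, $1\le l<n$, centred at the first $n-1$ coordinates of $\mathbf a_i$. It has measure $\delta^{n-1}N^{-n(n-1)/2}$. By partial summation, $G(\mathbf a_i)\lesssim G(\mathbf b,\alpha)$ for $\mathbf b\in B_i$.

If a point lies in exactly $w$ of the boxes, then each of those boxes has $M_i\ge w$. Hence $\sum_i\mathbf 1_{B_i}/M_i\le1$. Multiply by $G(\mathbf b,\alpha)^t$ and integrate in $\mathbf b$. ∎

**Lemma 6.** *Let $c$ be a positive integer, $X\ge1$ and $0<X\eta<1/2$. Put $J(\alpha)=\#\{1\le v\le X:\|cv\alpha\|\le\eta\}$. Then $|\{J\ge w\}|\le2X\eta\, w^{-2}$ for all $w>0$.*

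*Proof.* We may assume $c=1$ and $w\ge1$. To each $v$ that is counted, attach the vector $(v,a)$, where $a$ is the integer nearest $v\alpha$. Two such vectors have determinant of modulus at most $2X\eta<1$, so they are parallel. All of them are therefore positive multiples of one primitive vector $(q,a_0)$.

If there are at least $w$ of them, then $q\le X/w$ and $\|q\alpha\|\le\eta/w$. For each $q$, the second condition holds on a set of measure $2\eta/w$. ∎

## 4. Mean values of the operator norms

Apply Section 2 to $u(y)=e(\theta y^k)\mathbf 1_{[0,N)}(y)$. This defines $\nu_m(\theta)$, $\omega_m(\theta)$ and $K_h(\theta)$. In particular,
$$\nu_2(\theta)=\sup_\xi N^{-1}\Big|\sum_{0\le y<N}e(\theta y^k+\xi y)\Big|.$$

For $1\le h<N$ put
$$P_h(y)=\frac{(y+h)^k-y^k}h,\qquad\phi_h(\alpha)=N^{-1}\Big|\sum_{0\le y<N-h}e(\alpha P_h(y))\Big|.$$
Then $P_h\in\mathbb Z[y]$ has degree $k-1$ and leading coefficient $k$, and $|K_{\pm h}(\theta)|=\phi_h(h\theta)$.

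Let $\mu$ be the measure on pairs $(\alpha,h)$ given by Lebesgue measure times $N^{-1}$ times counting measure. Its mass is less than $1$. Define
$$I(r)=\int\phi_h(\alpha)^r\,d\mu,\qquad V_m(\theta)=N^{-1}\sum_{h=1}^{N-1}\phi_h(h\theta)^{m/2}.$$
The function $I$ is nonincreasing. Lemmas 3 and 4 give
$$\omega_m^m\le2V_m,\qquad\int V_m=I(m/2),\qquad I(r_j)\lessapprox N^{-j}\quad(1\le j\le k-1).\tag{4.1}$$

Different dilates of periodic functions are almost orthogonal. This classical fact gains one further factor of $N$.

**Lemma 7.** *For $m\ge2$, $\ \int\big(V_m-I(m/2)\big)^2\lessapprox N^{-1}I(m)+N^{-2k}$.*

*Proof.* The Fourier coefficients of $F_h(\theta)=\phi_h(h\theta)^{m/2}$ are supported on multiples of $h$. For $0<|v|\le N^{2k}$, Cauchy–Schwarz and the divisor bound give
$$|\widehat{V_m}(v)|^2\lessapprox N^{-2}\sum_h|\widehat{F_h}(v)|^2.$$
By Parseval's identity, these frequencies contribute $\lessapprox N^{-1}I(m)$.

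The function $V_m$ is Lipschitz with constant $O(N^k)$. So the frequencies $|v|>N^{2k}$ contribute $\lesssim N^{-4k}\|V_m'\|_2^2\lesssim N^{-2k}$. ∎

**Proposition 8.** $\int\omega_2^\sigma\lessapprox N^{-k}$.

*Proof.* Let $t=k(k+1)$. For a given $\theta$, choose $\xi$ attaining $\nu_2(\theta)$. Apply Lemma 5, with $n=k$ and $\delta=1/4$, to the coefficient vectors of the polynomials
$$\theta(y-x)^k+\xi(y-x),\qquad1\le x\le N,$$
with constant terms omitted. Each vector has $G\ge\nu_2(\theta)$. The coefficient of $y^{k-1}$ is $-kx\theta$, so $M_x\le1+2J(\theta)$, where
$$J(\theta)=\#\{1\le v\le N:\|kv\theta\|\le N^{1-k}/4\}.$$
Therefore
$$\int\frac{\nu_2^t}{1+2J}\lessapprox N^{-k-1}.\tag{4.2}$$

For $w\ge1$, Lemma 6 and Hölder's inequality give
$$\int_{w\le J<2w}\nu_2^{2t/3}\lessapprox(wN^{-k-1})^{2/3}(N^{2-k}w^{-2})^{1/3}=N^{-k}.$$
Since $\sigma\ge2t/3$ and $\omega_2\le\nu_2\le1$, summing over dyadic $w\le N$ disposes of the set $\{J\ge1\}$. On the remaining set, (4.2) gives
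$$\int_{J=0}\omega_2^t\lessapprox N^{-k-1}.\tag{4.3}$$

Lemma 4(b) gives $\int\omega_2^6\lessapprox N^{-2}$. If $k=3$, then this bound, (4.3) and Cauchy–Schwarz finish the proof.

Let $k\ge4$, and let $j$ attain the minimum defining $\sigma$. We claim there is a set $\Omega\subset\mathbb T$ such that
$$\int_\Omega\omega_2^{r_j}\lessapprox N^{-j},\qquad\omega_2\lessapprox N^{-1/4}\ \text{ off }\Omega.\tag{4.4}$$

If $j\ge5$, then $r_j=j(j+1)$, and Lemma 4(b) allows $\Omega=\mathbb T$.

If $2\le j\le4$, put $m=2^{j-1}$, so that $r_j=2m$ and $r_{j-1}=m$. Let $\Omega=\{V_m>2I(m/2)\}$. By (4.1) and Hölder's inequality, $\omega_2^m\lesssim V_2^{m/2}\le V_m$. On $\Omega$ we have $V_m\le2(V_m-I(m/2))$, so Lemma 7 and (4.1) give the first part of (4.4). Off $\Omega$,
$$\omega_2^m\lesssim I(m/2)\le I(4)^{m/8}\lessapprox N^{-m/4}.$$
This proves the claim.

Combine (4.4) and (4.3) by Hölder's inequality, with weights $\frac1{k+1-j}$ and $\frac{k-j}{k+1-j}$. This gives $\int_{\Omega\cap\{J=0\}}\omega_2^\sigma\lessapprox N^{-k}$. Finally, since $\sigma\ge4k-2$,
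$$\int_{\mathbb T\setminus\Omega}\omega_2^\sigma\lessapprox N^{-(\sigma-6)/4}\int\omega_2^6\lessapprox N^{-(\sigma+2)/4}\le N^{-k}.\qquad∎$$

In the next lemma, the shift and the difference $h$ each gain a factor of $N$ in Lemma 5.

**Lemma 9.** $I(\rho/2)\lessapprox N^{1-k}$.

*Proof.* For $k=3,4$ this follows from (4.1), because $\rho/2\ge r_{k-1}$. Assume $k\ge5$, and put $n=k-1\ge4$ and $t=n(n+1)$.

*Step 1: a weighted mean value.* Apply Lemma 5 to the coefficient vectors of $\alpha P_h(y-x)$, for $1\le x\le N$ and $1\le h<N$. The vector indexed by $(x,h)$ has $G\ge\phi_h(\alpha)$. With $z=h-2x$,
$$P_h(y-x)=ky^n+\binom k2z\,y^{n-1}+\binom k3\frac{3z^2+h^2}4\,y^{n-2}+\cdots.$$
If the vectors indexed by $(x,h)$ and $(x',h')$ are close, then
$$\Big\|\alpha\binom k2(z-z')\Big\|\le\delta N^{1-n},\qquad\Big\|\alpha\binom k3\frac{3(z^2-z'^2)+h^2-h'^2}4\Big\|\le\delta N^{2-n}.$$
Multiply the second expression by $4\binom k2$, and subtract the first multiplied by $3\binom k3(z+z')$. Note that $|z+z'|\le4N$. With $c=\binom k2\binom k3$ and $\delta$ small in terms of $k$, we obtain
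$$\|c\alpha(z-z')\|\le N^{1-n}/10,\qquad\|c\alpha(h^2-h'^2)\|\le N^{2-n}/10.$$

Define
$$J(\alpha)=\#\{1\le v\le3N:\|cv\alpha\|\le N^{1-n}/10\},$$
$$U(\alpha,h)=\#\{1\le h'<N:\ h'\ne h,\ \|c\alpha(h^2-h'^2)\|\le N^{2-n}/10\}.$$
The pair $(z',h')$ determines $(x',h')$, and $|z-z'|\le3N$. So $M_{(x,h)}\le W:=(1+2J)(1+U)$. Lemma 5 gives $N\sum_h\phi_h(\alpha)^t/W\lesssim\Gamma(k\alpha)$, and hence
$$\int\frac{\phi_h(\alpha)^t}{W}\,d\mu\lessapprox N^{-n-2}.\tag{4.5}$$

*Step 2: the distribution of $W$.* By Lemma 6 and the bound $J\le3N$,
$$\mu\{J\ge w\}\lesssim N^{3-n}w^{-3}.$$

To treat $U$, put $L(\alpha)=\#\{1\le v\le N^2:\|cv\alpha\|\le N^{2-n}/5\}$. Since $n\ge4$, Lemma 6 applies and gives $|\{L\ge w\}|\lesssim N^{4-n}w^{-2}$. Therefore $\int_{L\ge w}L\lesssim N^{4-n}/w$.

By the divisor bound, the number of ordered pairs $h_1\ne h_2$ in $[1,N)$ with $\|c\alpha(h_1^2-h_2^2)\|\le N^{2-n}/5$ is at most $BL(\alpha)$, where $B\lessapprox1$. Any two distinct members of the set consisting of $h$ and the $h'$ counted by $U(\alpha,h)$ form such a pair. Consequently
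$$\sum_hU(\alpha,h)\le BL(\alpha),\qquad U(\alpha,h)^2\le BL(\alpha).$$
It follows that
$$\mu\{U\ge w\}\le\frac1{Nw}\int_{BL\ge w^2}BL\lessapprox N^{3-n}w^{-3}.$$

If $W\ge2$, then $W\le6\max(J,U)^2$. Hence
$$\mu\{W\ge w\}\lessapprox N^{3-n}w^{-3/2}\qquad(w\ge2).\tag{4.6}$$

*Step 3: Hölder's inequality.* For $w\ge2$, (4.5) and (4.6) give
$$\int_{w\le W<2w}\phi_h^{3t/5}\,d\mu\lessapprox(wN^{-n-2})^{3/5}(N^{3-n}w^{-3/2})^{2/5}=N^{-n}.$$
By (1.3), $\rho/2\ge3t/5$. Summing over dyadic $w\lesssim N^2$ disposes of $\{W\ge2\}$.

Let $j$ attain the minimum defining $\rho$. On $\{W=1\}$, combine $I(r_j)\lessapprox N^{-j}$ with (4.5), using the weights $\frac2{n+2-j}$ and $\frac{n-j}{n+2-j}$. The resulting exponent is $\rho/2$, and the resulting bound is $\lessapprox N^{-n}$. ∎

We can now prove the main estimate.

**Proposition 10.** *There is a continuous function $s:[2,\infty)\to(0,\infty)$ such that*
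$$\int\omega_m^{s(m)}\lessapprox N^{-k},$$
*and such that $d>s(m)$ whenever $d/m>\max\{2,\kappa(d)\}$.*

*Proof.* By (1.3), Cauchy–Schwarz and (4.1),
$$I(\rho/4)^2\le I(r_{\lfloor k/2\rfloor})\,I(r_{\lceil k/2\rceil})\lessapprox N^{-k}.$$
Lemmas 7 and 9 now give
$$\int\omega_{\rho/2}^\rho\le4\int V_{\rho/2}^2\lessapprox I(\rho/4)^2+N^{-1}I(\rho/2)+N^{-2k}\lessapprox N^{-k}.\tag{4.7}$$

For $2\le m\le\rho/2$, define $\vartheta\in[0,1]$ and $s(m)$ by
$$\frac1m=\frac{1-\vartheta}2+\frac{2\vartheta}\rho,\qquad\frac1{s(m)}=\frac{1-\vartheta}\sigma+\frac\vartheta\rho.$$
Then $\omega_m\le\omega_2^{1-\vartheta}\omega_{\rho/2}^\vartheta$. The mean value bound follows from Proposition 8, (4.7) and Hölder's inequality.

In this range $1/m=\kappa(s(m))/s(m)$, since both sides are affine in $\vartheta$ and agree at $\vartheta=0,1$. The function $x\mapsto x/m-\kappa(x)$ is strictly increasing and vanishes at $s(m)$. So $d/m>\kappa(d)$ implies $d>s(m)$.

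For $m\ge\rho/2$, take $s(m)=2m$. Log-convexity and $\omega_\infty\le1$ give $\omega_m^{2m}\le\omega_{\rho/2}^\rho$, so (4.7) applies. ∎

## 5. The circle method

Now let $N$ run over $2,4,8,\dots$, and put
$$u_{N,\theta}(y)=N^{-1}e(\theta y^k)\mathbf 1_{[0,N)}(y).$$
For a function $g$ on $\mathbb Z$, let $g^{\otimes d}(y)=\prod_i g(y_i)$. By Fubini's theorem, the $\ell^p(\mathbb Z^d)$ convolution norm of $g^{\otimes d}$ is at most the $d$-th power of the $\ell^p(\mathbb Z)$ convolution norm of $g$.

Let $\mathfrak M_N\subset\mathbb T$ consist of the points $\theta=a/q+\beta N^{-k}$ with
$$1\le a\le q,\qquad(a,q)=1,\qquad q(1+|\beta|)\le N^{1/4},$$
and let $\mathfrak m_N=\mathbb T\setminus\mathfrak M_N$. Define
$$\mathcal Mf=\sup_NN^k\int_{\mathfrak M_N}|u_{N,\theta}^{\otimes d}*f|\,d\theta,\qquad\mathcal E_Nf=N^k\int_{\mathfrak m_N}|u_{N,\theta}^{\otimes d}*f|\,d\theta.$$

If $(N/2)^k\le\lambda<N^k$, then $\lambda^{1-d/k}\lesssim N^{k-d}$ and
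$$N^{k-d}\sum_{\substack{y_1,\dots,y_d\ge0\\ y_1^k+\dots+y_d^k=\lambda}}f(x-y)=N^k\int e(-\lambda\theta)\,(u_{N,\theta}^{\otimes d}*f)(x)\,d\theta.$$
The $k$-sphere is covered by $2^d$ reflections of its nonnegative part. By positivity, it therefore suffices to prove our estimates for
$$\mathcal Mf+\sup_N\mathcal E_Nf.\tag{5.1}$$

**Proposition 11 (minor arcs).** *If $m\ge2$ and $d/m>\max\{2,\kappa(d)\}$, then*
$$\|\mathcal E_Nf\|_{m'}\lesssim\big(N^{k-d/m}+N^{-\eta(m)}\big)\|f\|_{m'},$$
*where $\eta(m)>0$ depends continuously on $m$.*

*Proof.* Let $Y=N^{1/4}/2$ and $\theta\in\mathfrak m_N$. By Dirichlet's theorem there is a reduced fraction $a/q$ with $q\le N^k/Y$ and $|q\theta-a|\le YN^{-k}$. If $q\le Y$, then $\theta\in\mathfrak M_N$. So $q>Y$, and (B) gives $\nu_2(\theta)\lesssim N^{-\tau}$ with $\tau=2^{-k-2}$.

By Lemma 3, $\omega_m\le\omega_2^{2/m}\lesssim N^{-2\tau/m}$ on $\mathfrak m_N$. Minkowski's inequality, Lemma 3 and Proposition 10 bound the norm of $\mathcal E_N$ by
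$$N^k\int_{\mathfrak m_N}\nu_m^d\lesssim N^{k-d/m}+N^k\int_{\mathfrak m_N}\omega_m^d\lesssim N^{k-d/m}+N^{\varepsilon-2\tau(d-s(m))/m}.$$
Take $\eta(m)=\tau(d-s(m))/m$. ∎

The first term carries no factor $N^\varepsilon$. This is essential at the endpoint.

**Proposition 12 (major arcs).** *If $d>4k-4$ and $2\le m\le d/k$, then $\mathcal M$ is bounded on $\ell^{m'}(\mathbb Z^d)$.*

*Proof.* Put $p=m'$. As in [MSW], we factor the kernel into an arithmetic part and a scale-dependent part.

*Step 1: factorization.* Let $\theta=a/q+\beta N^{-k}$ be as in the definition of $\mathfrak M_N$. Put $b=1+|\beta|$ and $R=N/q$, so that $R\ge b^2$. Define
$$g_{a,q}(y)=q^{-1}e(ay^k/q)\mathbf 1_{[0,q)}(y),\qquad\psi_R(z)=R^{-1}e(\beta(z/R)^k)\mathbf 1_{[0,R)}(z).$$
Let $\psi_{R,q}$ be supported on $q\mathbb Z$, with $\psi_{R,q}(qz)=\psi_R(z)$.

At $y=qz+r$ with $0\le r<q$,
$$(\psi_{R,q}*g_{a,q})(y)=N^{-1}e(ay^k/q)\,e(\beta(qz/N)^k)\,\mathbf 1_{[0,N)}(qz).$$
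Hence $\|u_{N,\theta}-\psi_{R,q}*g_{a,q}\|_1\lesssim qb/N\le N^{-3/4}$. Both kernels have $\ell^1$ norm at most $2$, so the same bound holds for the difference of their $d$-th tensor powers.

For fixed $N$, the admissible triples $(q,a,\beta)$ have total measure $O(N^{1/2})$. The errors thus contribute $\lesssim\sum_NN^{-1/4}\|f\|_p$. It follows that
$$\|\mathcal Mf\|_p\lesssim\|f\|_p+\sum_{q\ge1}\sum_{\substack{1\le a\le q\\(a,q)=1}}\int_{\mathbb R}\Big\|\sup_R\big|\psi_{R,q}^{\otimes d}*g_{a,q}^{\otimes d}*f\big|\Big\|_p\,d\beta,\tag{5.2}$$
where $R$ runs over the numbers $2^i/q\ge b^2$.

*Step 2: the arithmetic factor.* Apply Lemma 3 to $g_{a,q}$, with $q$ in place of $N$. For $0<h<q$, the phase in $K_h$ is $ahP_h(y)/q$. It has degree $k-1\ge2$ and leading coefficient $akh/q$. Completing the sum changes only the linear coefficient, so (C) gives
$$|K_{\pm h}|\lesssim q^\varepsilon\big((h,q)/q\big)^{1/(k-1)}.$$
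Grouping $h$ by $l=(h,q)$, we find
$$\nu_m^m\lesssim q^{-1}+q^\varepsilon\sum_{l\mid q}\frac1l\Big(\frac lq\Big)^{m/(2k-2)}\lesssim q^{2\varepsilon-\min\{1,\,m/(2k-2)\}}.$$
Thus
$$\|g_{a,q}^{\otimes d}*f\|_p\lesssim q^{\varepsilon-\chi}\|f\|_p,\qquad\chi=\min\Big\{\frac dm,\frac d{2k-2}\Big\}>2.\tag{5.3}$$

*Step 3: the scale-dependent factor.* We claim that
$$\Big\|\sup_R|\psi_R^{\otimes d}*f|\Big\|_p\lesssim b^{\varepsilon-2d/(km)}\|f\|_p.\tag{5.4}$$
The supremum is dominated by the Hardy–Littlewood maximal function. It is therefore bounded on each $\ell^{p_1}$, $p_1>1$, uniformly in $\beta$ and $q$. By interpolation with $p_1$ near $1$, it suffices to prove (5.4) for $p=2$.

Write $\widehat{\psi_R}(\xi)=\sum_z\psi_R(z)e(\xi z)$ for $|\xi|\le1/2$. Comparing the sum with an integral gives
$$\widehat{\psi_R}(\xi)\int_0^1e(\xi x)\,dx=\int_0^1e(\beta x^k+R\xi x)\,dx+O(b/R).$$
The integral on the left has modulus at least $2/\pi$. So (D) gives $|\widehat{\psi_R}(\xi)|\lesssim b^{-1/k}$. Partial summation also gives $|\widehat{\psi_R}(\xi)|\lesssim b/(R|\xi|)$.

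Let $\Pi_R$ be the uniform probability measure on $\mathbb Z^d\cap[0,R)^d$, and put $H_R=\psi_R^{\otimes d}-\widehat{\psi_R}(0)^d\,\Pi_R$. Then $H_R$ has sum zero, and for $\xi\in[-1/2,1/2]^d$,
$$|\widehat{H_R}(\xi)|\lesssim\min\Big\{b^{-d/k},\ R|\xi|,\ \frac b{R|\xi|}\Big\}.$$
Hence $\sum_R|\widehat{H_R}(\xi)|^2\lesssim b^{-2d/k}\log(2b)$.

Bound $\sup_R|H_R*f|$ by the square function and apply Plancherel's theorem. The remaining term is at most a constant times $b^{-d/k}$ times the Hardy–Littlewood maximal function. This proves (5.4).

*Step 4: summation.* Working on each coset of $q\mathbb Z^d$, we see that (5.4) also holds with $\psi_{R,q}$ in place of $\psi_R$. By (5.3), the sum in (5.2) is at most a constant times
$$\|f\|_p\sum_{q\ge1}q^{1+\varepsilon-\chi}\int_{\mathbb R}(1+|\beta|)^{\varepsilon-2d/(km)}\,d\beta.$$
This is finite for small $\varepsilon$, because $\chi>2$ and $2d/(km)\ge2$. ∎

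## 6. Proofs of the theorems

**Strong type.** Let $d>\sigma$, so that $d>4k-4$. Suppose that $m=p'\ge2$ satisfies
$$d/m>\max\{k,\kappa(d)\}.$$
By Proposition 12, $\mathcal M$ is bounded on $\ell^p$. By Proposition 11, the $\ell^p$ norms of the operators $\mathcal E_N$ are summable over dyadic $N$. By (5.1), $A_*$ is bounded on $\ell^p$ for
$$\frac d{d-\max\{k,\kappa(d)\}}<p\le2.$$

This range contains $p=2$, because $\max\{k,\kappa(d)\}<d/2$. The $\ell^2$ operator norm of $A_\lambda$ equals the total mass of its nonnegative kernel, so these masses are uniformly bounded. Hence $A_*$ is bounded on $\ell^\infty$, and interpolation covers $p>2$.

This proves Theorem 2. Together with the point-mass example in Section 1, it also proves the second assertion of Theorem 1.

**Weak type.** Let $d>D_k$, so that $\kappa(d)<k$, and let $p=d/(d-k)$. Proposition 12 with $m=d/k$ shows that $\mathcal M$ is bounded on $\ell^p$. By (5.1) and homogeneity, it remains to show that
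$$\#\{x:\sup_N\mathcal E_Nf(x)>1\}\lesssim\|f\|_p^p.\tag{6.1}$$

Proposition 11 applies at $m=d/k>2$, and $\eta$ is continuous and positive there. So we can fix $m\in[2,d/k)$ with $0<d/m-k\le\eta(m)$. Put $r=m'>p$. Since $(k-d/m)r=(d-k)(p-r)$, we have
$$\|\mathcal E_Ng\|_r^r\lesssim N^{(d-k)(p-r)}\|g\|_r^r\qquad\text{for all }g.\tag{6.2}$$

Define the exceptional set
$$X=\bigcup_{y:\,|f(y)|\ge1}\big\{x\in\mathbb Z^d:|x-y|_\infty\le|f(y)|^{1/(d-k)}\big\}.$$
Then $\#X\lesssim\sum_y|f(y)|^{d/(d-k)}=\|f\|_p^p$.

The value $\mathcal E_Nf(x)$ depends only on the values $f(y)$ with $|x-y|_\infty<N$. If $x\notin X$, all of these satisfy $|f(y)|\le N^{d-k}$. So off $X$ we have $\mathcal E_Nf=\mathcal E_Nf_N$, where $f_N=f\,\mathbf 1_{\{|f|\le N^{d-k}\}}$.

By Chebyshev's inequality and (6.2),
$$\#\{x\notin X:\sup_N\mathcal E_Nf(x)>1\}\le\sum_N\|\mathcal E_Nf_N\|_r^r\lesssim\sum_{y:\,f(y)\ne0}|f(y)|^r\sum_{N:\,N^{d-k}\ge|f(y)|}N^{(d-k)(p-r)}.$$
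Since $r>p$, the inner sum is a geometric series and is $\lesssim|f(y)|^{p-r}$. The right side is therefore $\lesssim\|f\|_p^p$. This proves (6.1) and completes the proof of Theorem 1. ∎
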